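\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[a4paper,top=3cm,bottom=3cm,left=2cm,right=2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Aut}{\mathrm{Aut}(X,\mu)}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title{The Optimal Rate in Spectral Strong Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ab\'ert proved that a subgroup $H$ whose relative spectral radius $\rho_H$ exceeds the spectral radius $\rho$ of a measure preserving action has finitely many ergodic components and a spectral gap of unspecified size. We show that, apart from an explicitly bounded number of eigenvalues, the random walk conditioned to end in $H$ contracts at the exponential rate $\sqrt{\rho/\rho_H}$. This rate is optimal in the whole range of the parameters. As an application, we replace $5/6$ by $\delta/2+39/128$ in Gamburd's theorem on congruence covers of thin subgroups of $\SL_2(\mathbb Z)$, and give a numerical spectral gap for the Apollonian group.
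\end{abstract}

\section{Introduction}

Throughout, $(X,\mu)$ is a standard probability space, possibly finite, and functions are real valued. The group $\Aut$ of measure preserving automorphisms acts on $L^2(X)$ by $(gf)(x)=f(xg)$. A finite Borel measure $w$ on $\Aut$, or on a group acting on $X$, has total mass $|w|$ and defines the operator
\[
M_wf=\int gf\,dw(g).
\]
It is self-adjoint if $w$ is \emph{symmetric}, that is, invariant under inversion. For a probability measure $\lambda$ put
\[
\rho^+(\lambda)=\sup\left\{\langle M_\lambda f,f\rangle\mid f\in L^2_0(X),\ \|f\|=1\right\},
\]
where $L^2_0(X)$ is the orthogonal complement of the constants.

By the \emph{number of eigenvalues} of a self-adjoint operator $M$ in an interval we mean the rank of the spectral projection of that interval. So continuous spectrum makes this number infinite. The \emph{essential norm} $\|M\|_\ess$ is the infimum of the $\theta>0$ for which $M$ has finitely many eigenvalues outside $(-\theta,\theta)$.

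Let $\Gamma$ be a countable group with a symmetric probability measure $\lambda$ and a subgroup $H$. For even $n\geq2$ let
\[
\kappa_n=\lambda^{*n}(H)\qquad\text{and}\qquad\lambda_n^H=\frac1{\kappa_n}\lambda^{*n}|_H.
\]
Thus $\lambda^H_n$ is the law of the $n$-th step of the random walk, conditioned to lie in $H$. The \emph{relative spectral radius} is $\rho(\Gamma,H,\lambda)=\lim\kappa_n^{1/n}$, with $n$ running through the even numbers.

Suppose that $\lambda$ is uniform on a finite symmetric generating set, and that $\Gamma$ has a probability measure preserving (p.m.p.) action with $\rho^+(\lambda)<\rho(\Gamma,H,\lambda)$. The main theorem of Ab\'ert \cite{abert} says that some finitely generated subgroup of $H$ then has finitely many ergodic components, and has spectral gap on each. The case of normal subgroups is due to Shalom. Ab\'ert shows that small sets expand and finishes by compactness, so the size of the gap remains unknown. As he points out, examples from \cite{abelek} rule out an explicit lower bound for the gap in general. Our first theorem shows that only boundedly many eigenvalues are responsible for this, and that the rest of the spectrum is exponentially small.

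\begin{theorem}\label{main}
Let $\Gamma$ be a countable group with a p.m.p.\ action on $(X,\mu)$, let $\lambda$ be a symmetric probability measure on $\Gamma$ and let $H\leq\Gamma$. Let $0\leq\rho<\rho(\Gamma,H,\lambda)$ and assume that $M_\lambda$ has $m<\infty$ eigenvalues in $(\rho,1]$. (If $\rho\geq\rho^+(\lambda)$, then $m=1$.) Then for all even $n\geq2$ and all $\theta>0$ with $\kappa_n\theta^2>2\rho^{n-1}$, the operator $M_{\lambda^H_n}$ has at most
\[
\frac{2m}{\kappa_n\theta^2-2\rho^{n-1}}
\]
eigenvalues in each of $[\theta,1]$ and $[-1,-\theta]$. In particular,
\[
\limsup_{n\to\infty}\big\|M_{\lambda_n^H}\big\|_\ess^{1/n}\leq\sqrt{\frac{\rho}{\rho(\Gamma,H,\lambda)}}\,.
\]
Moreover, some finitely generated subgroup of $H$ has finitely many ergodic components and spectral gap on each.
\end{theorem}

One would like to remove the square root, which would mean that nothing is lost in passing from $\Gamma$ to $H$. This turns out to be impossible, and for free groups we can give the exact answer.

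Let $\Gamma$ be free of rank $r\geq2$, let $S$ consist of the free generators and their inverses, and let $\lambda$ be uniform on $S$. Put $q=2r-1$ and $\Psi(x)=x+q/x$, and let $B_n$ be the ball of radius $n$. For $H\leq\Gamma$ and a p.m.p.\ action $\varphi$ of $\Gamma$ define
\begin{align*}
\omega(H)&=\limsup|H\cap B_n|^{1/n},\\
\omega(\varphi)&=\min\left\{\omega\geq\sqrt q\mid(q+1)\rho^+(\lambda)\leq\Psi(\omega)\right\},\\
\omega(H,\varphi)&=\limsup\big\|M_{1_{H\cap B_n}}\big\|_\ess^{1/n}.
\end{align*}
Grigorchuk's cogrowth formula \cite{grig} says that
\begin{equation}
(q+1)\rho(\Gamma,H,\lambda)=\Psi\big(\max\{\omega(H),\sqrt q\}\big).\tag{Cog}
\end{equation}
So the hypothesis of Ab\'ert's theorem corresponds to $\omega(H)>\omega(\varphi)$. The trivial upper bound for $\omega(H,\varphi)$ is $\omega(H)$.

\begin{theorem}\label{free}
Let $\Gamma$ be free of rank $r\geq2$.
\begin{enumerate}
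\item[(a)] Every subgroup $H$ and every p.m.p.\ action $\varphi$ satisfy
\[
\omega(H,\varphi)\leq\sqrt{\omega(H)\,\omega(\varphi)}.
\]
\item[(b)] For every $H_0\leq\Gamma$ and every $\omega$ with $\sqrt q\leq\omega\leq\omega(H_0)$, there is a subgroup $H\leq H_0$ of index at most two and a p.m.p.\ action $\varphi$ with $\omega(\varphi)=\omega$, such that equality holds in (a).
\end{enumerate}
\end{theorem}

Letting the rank grow, we get that the rate in Theorem \ref{main} is optimal for all values of the two spectral radii.

\begin{corollary}\label{optimal}
Let $0<\rho<\rho'\leq1$ and $\varepsilon>0$. There is a finitely generated free group $\Gamma$, a finitely generated subgroup $H$ and a p.m.p.\ action such that the simple random walk $\lambda$ satisfies $|\rho^+(\lambda)-\rho|<\varepsilon$, $|\rho(\Gamma,H,\lambda)-\rho'|<\varepsilon$ and
\[
\big\|M_{\lambda_n^H}\big\|_\ess^{1/n}\geq\sqrt{\rho/\rho'}-\varepsilon\qquad\text{for all even }n\geq2.
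\]
\end{corollary}

Like \cite{abert}, we obtain the upper bounds from a statement about one measure dominating another. In place of the expansion of sets, we control the spectrum directly.

\begin{lemma}\label{core}
Let $\lambda,\lambda_1$ be symmetric Borel probability measures on $\Aut$ with $\kappa\lambda_1\leq\lambda$, where $\kappa>0$. Let $0\leq\rho<1$ and assume that $M_\lambda$ has at most $m$ eigenvalues in $(\rho,1]$. If $\theta>0$ and $\kappa\theta^2>\rho$, then $M_{\lambda_1}$ has at most
\[
m\,\frac{1-\rho}{\kappa\theta^2-\rho}
\]
eigenvalues in each of $[\theta,1]$ and $[-1,-\theta]$.
\end{lemma}

For $m=\theta=1$ this is Ab\'ert's bound on the number of ergodic components. The proof squares a matrix coefficient to make it nonnegative. Tensor powers are a standard tool for matrix coefficients \cite{chh}, and the normalized tensor square that we use appears in the work of Barak, Raghavendra and Steurer \cite{brs}. The closest earlier statement known to us is due to Buhai, Hua, Steurer and V\'ari-Kakas \cite{bhsv}. It is essentially the case $\lambda_1=\lambda$ of the lemma for finite graphs and the interval $[-1,-\theta]$, with the fraction squared.

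For a compact connected group acting on itself and $\kappa\geq2\rho$, Ab\'ert bounds the gap of $\lambda_1$ from below by a constant times $\rho^2/\log^2(2/\rho)$, and asks whether the logarithm is needed. Nonnegative matrix coefficients also give the correct order of magnitude here, for all $\kappa>\rho$.

\begin{theorem}\label{compact}
Let $G$ be a compact connected group acting on itself by translations, and let $0\leq\rho<\kappa\leq1$. Let $\lambda,\lambda_1$ be Borel probability measures on $G$ with $\rho^+(\lambda)\leq\rho$ and $\kappa\lambda_1\leq\lambda$. Then
\[
1-\rho^+(\lambda_1)\geq\frac1{22}\cdot\frac{(\kappa-\rho)^3}{\kappa(1-\rho)^2}.
\]
In particular, the gap is at least $\kappa^2/176$ when $\kappa\geq2\rho$. For each $\rho$ and $\kappa$, the inequality fails on the circle if $1/22$ is replaced by a number larger than $\pi^2/6$.
\end{theorem}

The bounds in Theorem \ref{main} do not depend on the size of $X$, so they hold uniformly in families of finite Schreier graphs. The same is true for finite covers of hyperbolic orbifolds. Let $\HH$ be the hyperbolic space of dimension $D+1\geq2$. By a \emph{lattice} we mean a group acting properly and isometrically on $\HH$ with finite covolume; a finite kernel is allowed. We call a subgroup \emph{geometrically finite} if it has a finite-sided fundamental polyhedron.

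\begin{theorem}\label{hyp}
Let $\Gamma$ be a lattice and let $\Lambda\leq\Gamma$ be geometrically finite with critical exponent $\delta$. Let
\[
\frac D2\leq s_0<\delta\qquad\text{and}\qquad\frac{\delta+s_0}2<\sigma\leq\delta.
\]
Then there is $C$ with the following property. If $\Gamma'\leq\Gamma$ has finite index and the Laplacian on $L^2_0(\Gamma'\backslash\HH)$ has spectrum in $[s_0(D-s_0),\infty)$, then the Laplacian on $(\Lambda\cap\Gamma')\backslash\HH$ has at most $C$ eigenvalues in $[0,\sigma(D-\sigma)]$.
\end{theorem}

For a group $\Lambda$ of integral matrices, let $\Lambda(N)$ be the kernel of reduction modulo $N$. The bounds of Kim and Sarnak \cite{kim} and of Blomer and Brumley \cite{bb} now give the following.

\begin{corollary}\label{thin}
\begin{enumerate}
\item[(a)] Let $\Lambda\leq\SL_2(\mathbb Z)$ be finitely generated with $\delta>39/64$, and let
\[
\frac\delta2+\frac{39}{128}<\sigma\leq\delta.
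\]
There is $N_0$ such that for all $N\geq1$, every $L^2$ eigenfunction on $\Lambda(N)\backslash\HH^2$ with eigenvalue at most $\sigma(1-\sigma)$ is invariant under $\Lambda(\gcd(N,N_0))$.
\item[(b)] Let $\Lambda\leq\SL_2(\mathbb Z[i])$ be geometrically finite with $\delta>39/32$, and let $\delta/2+39/64<\sigma\leq\delta$. There is $N_0$ such that for all $N\geq1$, every $L^2$ eigenfunction on $\Lambda(N)\backslash\HH^3$ with eigenvalue at most $\sigma(2-\sigma)$ is invariant under $\Lambda(N_0)$.
\end{enumerate}
\end{corollary}

Building on the method of Sarnak and Xue \cite{sx}, Gamburd \cite{gamburd} proved the absence of new eigenvalues in (a) for $\sigma>5/6$ and large prime levels. For Schottky groups with $\delta>4/5$ and levels without small prime factors, Calder\'on and Magee \cite{cm} lowered the threshold to $\delta/6+2/3$. Our threshold is smaller than both for every $\delta\leq1$. It allows cusps and arbitrary levels, and extends the range from $\delta>4/5$ to $\delta>39/64$. Bourgain, Gamburd and Sarnak \cite{bgs} obtain an unspecified gap for all $\delta>1/2$ and square-free levels. Under the generalized Riemann hypothesis, Soares \cite{soares} reaches $5\delta/6$ for Hecke covers of Schottky surfaces with $\delta>3/4$ and almost all prime levels. In that setting his threshold is the smaller one when $\delta<117/128$.

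Magee \cite{magee} extended Gamburd's theorem to higher dimensions. Part (b) covers the Apollonian group, whose orientation preserving part is realized in $\SL_2(\mathbb Z[i])$ (see \cite{bk}) and has $\delta=1.3056\ldots$ \cite{mcmullen}. Here one can take $\sigma=1.263$. A uniform gap for this group was proved by Varj\'u in the appendix to \cite{bk}; we know of no earlier numerical value.

Our argument does not give a value for $N_0$. Selberg's eigenvalue conjecture would extend (a) to all $\delta>1/2$, with threshold $\delta/2+1/4$, but we cannot reach this range unconditionally. The optimality results above concern general p.m.p.\ actions, and we do not claim that Corollary \ref{thin} is optimal.
\bigskip

\noindent\textbf{Ramanujan actions. }An action $\varphi$ of a free group is Ramanujan if $\omega(\varphi)=\sqrt q$. For such actions Theorem \ref{free} gives $\omega(H,\varphi)\leq q^{1/4}\omega(H)^{1/2}$, and this is attained. Taking $H_0=\Gamma$, we get a Ramanujan action and a subgroup of index two with $\omega(H,\varphi)=q^{3/4}$. So the Ramanujan bound can fail badly on a subgroup of finite index, even if finitely many eigenvalues are ignored. At the other end of the range, when $\omega=\omega(H_0)$, the subgroup $H$ in our construction has an infinite dimensional space of invariant functions. Hence the strict inequality in the hypothesis of Theorem \ref{main} is needed.
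\bigskip

Section \ref{prelim} contains the squaring argument and two lemmas on representations of free groups. In Section \ref{pmp} we prove Lemma \ref{core}, Theorems \ref{main} and \ref{free} and Corollary \ref{optimal}. Compact groups and finite covers are treated in Section \ref{homog}.

\section{Preliminaries}\label{prelim}

The first lemma dominates the square of an averaged matrix coefficient by matrix coefficients of the same action. Property (ii) says that the new functions cannot concentrate on a subspace of small dimension.

\begin{lemma}\label{square}
Let $f_1,\ldots,f_k\in L^2(X)$ be orthonormal and put $\phi(g)=\frac1k\sum_i\langle gf_i,f_i\rangle$. There are functions $h_{ij}\in L^2(X)$, $1\leq i,j\leq k$, such that
\begin{enumerate}
\item[(i)] $\sum_{i,j}\|h_{ij}\|^2=k$;
\item[(ii)] $\sum_{i,j}\langle h_{ij},u\rangle^2\leq\|u\|^2$ for all $u\in L^2(X)$;
\item[(iii)] $\sum_{i,j}\langle gh_{ij},h_{ij}\rangle\geq k\phi(g)^2$ for all $g\in\Aut$.
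\end{enumerate}
\end{lemma}

\noindent\textbf{Proof. }Let $F=(f_1,\ldots,f_k):X\to\mathbb R^k$ and $h_{ij}=f_if_j/|F|$, with the convention $0/0=0$. Pointwise we have $\sum h_{ij}^2=|F|^2$, and integrating gives (i).

For a real $k\times k$ matrix $a$ we have
\[
\Big|\sum_{i,j}a_{ij}h_{ij}\Big|=\frac{|F\cdot aF|}{|F|}\leq|aF|.
\]
By orthonormality, $\int|aF|^2d\mu=\sum a_{ij}^2$. So $a\mapsto\sum a_{ij}h_{ij}$ is a contraction from $\mathbb R^{k\times k}$ to $L^2(X)$. Its adjoint is also a contraction, which is (ii).

Finally, the Cauchy--Schwarz inequality gives
\[
k^2\phi(g)^2=\Big(\int F(xg)\cdot F(x)\,d\mu\Big)^2\leq\int|F(xg)||F(x)|\,d\mu\int\frac{(F(xg)\cdot F(x))^2}{|F(xg)||F(x)|}\,d\mu.
\]
The first integral on the right is at most $k$, since $g$ preserves $\mu$. The second equals $\sum\langle gh_{ij},h_{ij}\rangle$. This proves (iii). $\square$\bigskip

In the rest of this section $\Gamma$ is free of rank $r$, with $S$, $q$ and $\Psi$ as in the introduction, and $A=\sum_{s\in S}s$. Representations are orthogonal. For a real number $b$, the inequality $\tau(A)\leq b$ is meant in the sense of quadratic forms.

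We use the following theorem of Marcus, Spielman and Srivastava \cite{mss}. The edges of a finite simple graph with degrees at most $q+1$ can be given signs so that all eigenvalues of the signed adjacency matrix are at most $2\sqrt q$.

\begin{lemma}\label{sign}
For every $H_0\leq\Gamma$ there is a representation $\tau$ of $\Gamma$ on $\ell^2(\Gamma/H_0)$ with $\tau(g)\delta_y=\pm\delta_{gy}$ for all $g,y$, such that $\tau(A)\leq2\sqrt q$.
\end{lemma}

\noindent\textbf{Proof. }The Schreier graph has an edge from $y$ to $ay$ for each coset $y$ and each free generator $a$. Any signing $\epsilon(y,a)$ of these edges defines a representation by $\tau(a)\delta_y=\epsilon(y,a)\delta_{ay}$, and $\tau(A)$ is the signed adjacency operator.

Give all loops the sign $-1$, so that they contribute a nonpositive diagonal operator. Group parallel edges into disjoint pairs as long as possible, and give opposite signs to the two edges of each pair, so that they cancel. The remaining edges form a simple graph with degrees at most $q+1$. Each of its finite induced subgraphs has a signing with eigenvalues at most $2\sqrt q$. By compactness of the space of signings, one signing satisfies this bound on all finitely supported vectors, and hence on $\ell^2(\Gamma/H_0)$. $\square$\bigskip

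Next we need a representation with the matrix coefficient $t^{|g|}$ of Haagerup \cite{haagerup}. We use an explicit model that goes back to Pytlik and Szwarc \cite{ps}. Let $0<t\leq1$ and $c=\sqrt{1-t^2}$. For $s\in S$ define $\beta_t(s)$ on $\ell^2(\Gamma)$ by
\[
\delta_e\mapsto t\delta_e+c\delta_s,\qquad\delta_{s^{-1}}\mapsto c\delta_e-t\delta_s,\qquad\delta_g\mapsto\delta_{sg}\quad(g\neq e,s^{-1}).
\]
This operator is orthogonal with inverse $\beta_t(s^{-1})$, so $\beta_t$ extends to a representation of $\Gamma$. By induction on the word length $|g|$, the vector $\beta_t(g)\delta_e-t^{|g|}\delta_e$ is supported on the nonempty prefixes of $g$. Hence
\[
\langle\beta_t(g)\delta_e,\delta_e\rangle=t^{|g|}.
\]

\begin{lemma}\label{damp}
Let $\xi$ be a representation of $\Gamma$, let $0<t\leq1$ and let $x>1$. If $\xi(A)\leq\Psi(x/t)$, then $(\xi\otimes\beta_t)(A)\leq\Psi(x)$.
\end{lemma}

\noindent\textbf{Proof. }Put $z=1/x$ and $p=tz<1$. The assumption is $1+qp^2-p\,\xi(A)\geq0$. We have to show that
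\[
Q=(1+qz^2)\|u\|^2-z\langle(\xi\otimes\beta_t)(A)u,u\rangle\geq0
\]
for every vector $u=\sum_gu_g\otimes\delta_g$.

Let $\alpha=\langle\xi(A)u_e,u_e\rangle$, $y=(u_s)_{s\in S}$ and $v=(\xi(s)u_e)_{s\in S}$. On such $S$-tuples define the orthogonal involution $J$ by $(Jy)_s=\xi(s)y_{s^{-1}}$. Then $\|v\|^2=(q+1)\|u_e\|^2$ and $\langle Jv,v\rangle=\alpha$. From the definition of $\beta_t$,
\[
\langle(\xi\otimes\beta_t)(A)u,u\rangle=t\alpha+2c\langle v,y\rangle-t\langle Jy,y\rangle+2\sum_{g\neq e}\ \sum_{s:\,|sg|>|g|}\langle\xi(s)u_g,u_{sg}\rangle.
\]
In the last sum use $2z\langle\xi(s)u_g,u_{sg}\rangle\leq z^2\|u_g\|^2+\|u_{sg}\|^2$. Each $g\neq e$ has $q$ successors $sg$, and each word of length at least two is a successor exactly once. Therefore
\[
Q\geq(1+qz^2)\|u_e\|^2-p\alpha+\langle(1+pJ)y,y\rangle-2zc\langle v,y\rangle.
\]
The operator $1+pJ$ is positive, with inverse $(1-pJ)/(1-p^2)$. Minimizing over $y$ and using $z^2c^2=z^2-p^2$, we get
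\begin{align*}
Q&\geq(1+qz^2)\|u_e\|^2-p\alpha-\frac{z^2-p^2}{1-p^2}\big((q+1)\|u_e\|^2-p\alpha\big)\\
&=\frac{1-z^2}{1-p^2}\big((1+qp^2)\|u_e\|^2-p\alpha\big)\geq0.\qquad\square
\end{align*}

\section{Measure preserving actions}\label{pmp}

We begin with the upper bounds.
\bigskip

\noindent\textbf{Proof of Lemma \ref{core}. }Let $f_1,\ldots,f_k$ be orthonormal vectors in the spectral subspace of $M_{\lambda_1}$ belonging to one of the two intervals. Let $\phi$ and $h_{ij}$ be as in Lemma \ref{square}. Then $|\int\phi\,d\lambda_1|\geq\theta$. Since $\phi^2\geq0$, domination and (iii) give
\[
k\kappa\theta^2\leq k\kappa\int\phi^2d\lambda_1\leq k\int\phi^2d\lambda\leq\sum_{i,j}\langle M_\lambda h_{ij},h_{ij}\rangle.
\]
Let $(u_l)$ be an orthonormal basis of the spectral subspace of $M_\lambda$ for $(\rho,1]$. It has at most $m$ elements, and every $h\in L^2(X)$ satisfies
\[
\langle M_\lambda h,h\rangle\leq\rho\|h\|^2+(1-\rho)\sum_l\langle h,u_l\rangle^2.
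\]
Summing this over the $h_{ij}$ and using (i) and (ii), we obtain
\begin{equation}
k\kappa\theta^2\leq k\rho+(1-\rho)m.\tag{Count}
\end{equation}
This is the required bound on $k$. $\square$\bigskip

We will also use (Count) without normalization. Let $w_1\leq w$ be nonzero symmetric finite measures, and let $b\geq0$ satisfy $M_w\leq b$ on $L_0^2(X)$. If $\theta>0$ and $M_{w_1}$ has at least $k$ eigenvalues in one of $[\theta,\infty)$ and $(-\infty,-\theta]$, then
\begin{equation}
\theta^2\leq|w_1|\Big(b+\frac{|w|}k\Big).\tag{Mass}
\end{equation}
For $b<|w|$ this follows from (Count) applied to $w/|w|$ and $w_1/|w_1|$, with $m=1$. For $b\geq|w|$ it is trivial, since $\theta\leq|w_1|\leq|w|$. In particular, $\|M_{w_1}\|_\ess^2\leq b|w_1|$.
\bigskip

\noindent\textbf{Proof of Theorem \ref{main}. }Let $n$ be even and put
\[
\nu=\tfrac12\big(\lambda^{*(n-1)}+\lambda^{*n}\big).
\]
Then $M_\nu=P(M_\lambda)$ with $P(x)=x^{n-1}(1+x)/2$. This polynomial is nonpositive on $[-1,0]$ and at most $\rho^{n-1}$ on $[0,\rho]$. So $M_\nu$ has at most $m$ eigenvalues in $(\rho^{n-1},1]$. Since $\frac12\kappa_n\lambda_n^H\leq\nu$, Lemma \ref{core} bounds the number of eigenvalues of $M_{\lambda_n^H}$ in either interval by
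\[
m\,\frac{1-\rho^{n-1}}{\kappa_n\theta^2/2-\rho^{n-1}}\leq\frac{2m}{\kappa_n\theta^2-2\rho^{n-1}}.
\]
It follows that $\|M_{\lambda_n^H}\|_\ess^2\leq2\rho^{n-1}/\kappa_n$. Taking roots gives the asserted rate.

For the last statement, choose an even $n$ with $\kappa_n>2\rho^{n-1}$. Choose a finite symmetric set $T\subseteq H$ in the support of $\lambda^{*n}$ with $\lambda^{*n}(T)>2\rho^{n-1}$. The argument above applies to $\lambda^{*n}$ conditioned on $T$, and shows that its operator has essential norm less than $1$. So $1$ is an isolated eigenvalue of finite multiplicity. Its eigenspace consists of the $\langle T\rangle$-invariant functions. Hence $\langle T\rangle$ has finitely many ergodic components, with spectral gap on each. $\square$\bigskip

In a free group we can replace the random walk by a measure that dominates the counting measure of a ball.
\bigskip

\noindent\textbf{Proof of Theorem \ref{free}(a). }Let $\omega=\omega(\varphi)$, so $\sqrt q\leq\omega\leq q$. Define polynomials by $P_0=1$, $P_1=x$ and $P_{n+1}=xP_n-qP_{n-1}$. By induction, $P_n(A)$ is the sum of the elements $g\in B_n$ with $|g|\equiv n\pmod2$, and
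\[
P_n(y+q/y)=\sum_{i=0}^ny^{n-i}(q/y)^i\qquad(y\in\mathbb C\setminus\{0\}).
\]
Hence $|P_n(x)|\leq(n+1)\omega^n$ for real $x$ with $|x|\leq\Psi(\omega)$. Also, all $P_n$ are positive on $[2\sqrt q,q+1]$, so the recursion gives $P_{n+1}\leq(q+1)P_n$ there.

Let $n$ be odd and put $P=(q+1)P_n+P_{n+1}$. As $P_n$ is odd and $P_{n+1}$ is even, $P$ is nonpositive on $[-q-1,-2\sqrt q]$. Thus
\[
P\leq b=2(q+1)(n+2)\omega^n\quad\text{on }[-q-1,\Psi(\omega)].
\]
This interval contains the spectrum of $A$ on $L_0^2(X)$. The symmetric measure $w=P(A)$ therefore satisfies $M_w\leq b$ on $L_0^2(X)$, and $w\geq1_{B_{n+1}}$. By (Mass),
\[
\big\|M_{1_{H\cap B_j}}\big\|_\ess^2\leq2(q+1)(n+2)\,\omega^n\,|H\cap B_j|\qquad(j=n,n+1).
\]
Taking roots completes the proof. $\square$\bigskip

For the examples, recall the Gaussian construction \cite[Appendices D and E]{kechris}. For every orthogonal representation of $\Gamma$ on a separable Hilbert space there is a p.m.p.\ action for which $L_0^2(X)$ is the direct sum of the symmetric tensor powers of this representation, of all orders $k\geq1$. We use signs to make the first power small. The second power then determines $\omega(\varphi)$, while $H$ does not see the signs.
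\bigskip

\noindent\textbf{Proof of Theorem \ref{free}(b). }Let $\tau$ be given by Lemma \ref{sign}. The group $H_0$ acts on the vector $\delta_{H_0}$ by signs, so the stabilizer $H$ of this vector has index at most two in $H_0$. In particular $\omega(H)=\omega(H_0)$. Put
\[
t=\sqrt{\omega/\omega(H_0)}\qquad\text{and}\qquad\zeta=\tau\otimes\beta_t.
\]
We claim that
\begin{equation}
\zeta^{\otimes k}(A)\leq\Psi(\omega)\qquad(k\geq1).\tag{Pow}
\end{equation}
For $k=1$ this follows from Lemma \ref{damp}, since $\tau(A)\leq2\sqrt q\leq\Psi(\omega/t)$.

For $k\geq2$ write $\zeta^{\otimes k}\cong\tau\otimes\xi\otimes\beta_t\otimes\beta_t$ with a suitable representation $\xi$. A vector $u=\sum_y\delta_y\otimes u_y$ in the space of $\tau\otimes\xi$ satisfies
\[
\langle(\tau\otimes\xi)(A)u,u\rangle\leq\sum_{s\in S}\sum_{y\in\Gamma/H_0}\|u_y\|\|u_{sy}\|\leq\Psi(\omega(H_0))\|u\|^2.
\]
The last step is (Cog), since the norm of $A$ on $\ell^2(\Gamma/H_0)$ is $(q+1)\rho(\Gamma,H_0,\lambda)$. As $\omega(H_0)=\omega/t^2$, two applications of Lemma \ref{damp}, with $x=\omega/t$ and then $x=\omega$, prove (Pow).

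Let $\varphi$ be the Gaussian action of the direct sum of countably many copies of $\zeta$. Each symmetric power embeds in a multiple of some $\zeta^{\otimes k}$, so (Pow) gives $\omega(\varphi)\leq\omega$.

The unit vector $v=\delta_{H_0}\otimes\delta_e$ satisfies $\langle\zeta(h)v,v\rangle=t^{|h|}$ for $h\in H$. Its copies form an infinite orthonormal sequence in $L_0^2(X)$. Hence every symmetric finite measure $w$ on $H\cap B_n$ satisfies
\begin{equation}
\|M_w\|_\ess\geq\sum_hw(h)t^{|h|}\geq t^n|w|.\tag{Low}
\end{equation}
Together with part (a), this gives
\[
\sqrt{\omega(H)\omega}=t\,\omega(H)\leq\omega(H,\varphi)\leq\sqrt{\omega(H)\omega(\varphi)}\leq\sqrt{\omega(H)\omega}.
\]
So equality holds throughout, and $\omega(\varphi)=\omega$. $\square$\bigskip

\noindent\textbf{Proof of Corollary \ref{optimal}. }Let $H_0$ be generated by $\lceil\rho'r\rceil$ of the $r$ free generators, and let $\omega=\rho q$. Then $\omega(H_0)=2\lceil\rho'r\rceil-1$, so $\sqrt q<\omega<\omega(H_0)$ for large $r$. Take $H$, $\varphi$ and $t$ from the preceding proof. As $r\to\infty$ we have
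\[
\rho^+(\lambda)=\frac{\Psi(\omega)}{q+1}\to\rho,\qquad\rho(\Gamma,H,\lambda)=\frac{\Psi(\omega(H_0))}{q+1}\to\rho',\qquad t\to\sqrt{\rho/\rho'}.
\]
The probability measure $\lambda_n^H$ is supported on $H\cap B_n$, so (Low) gives $\|M_{\lambda_n^H}\|_\ess\geq t^n$. $\square$

\section{Homogeneous and profinite actions}\label{homog}

On a compact group every continuous positive definite function is controlled by the translation action. So we may use an exponential in place of the square.
\bigskip

\noindent\textbf{Proof of Theorem \ref{compact}. }Let $\mu$ be the Haar probability measure and let $f\in L_0^2(G)$ be a unit vector. Put
\[
d(g)=\|gf-f\|\qquad\text{and}\qquad\varepsilon=1-\langle M_{\lambda_1}f,f\rangle=\frac12\int d^2\,d\lambda_1.
\]
The function $d$ is continuous, $d(e)=0$ and $\int d^2d\mu=2$. As $G$ is connected, $d$ takes every value in $[0,\sqrt2]$. Given $a>0$, choose $g_j$ with $d(g_j)=2ja$ for all integers $0\leq j\leq1/(\sqrt2a)$. Since $|d(g_jg)-d(g_j)|\leq d(g)$, the sets $g_j\{d<a\}$ are disjoint. Hence $\mu\{d<a\}\leq\sqrt2a$.

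For $t>0$ let
\[
\eta(g)=e^{-td(g)^2/2}=e^{-t}e^{t\langle gf,f\rangle}.
\]
This function is positive definite by the Schur product theorem, and
\[
\int\eta\,d\mu=\int_0^\infty ta\,e^{-ta^2/2}\mu\{d<a\}\,da\leq\sqrt{\pi/t}.
\]
Write $\eta$ as the diagonal matrix coefficient of a unit vector in an orthogonal representation. The invariant component of this vector has squared norm $\int\eta\,d\mu$. By the Peter--Weyl theorem, the complement of the invariant vectors embeds in a multiple of $L^2_0(G)$. Therefore $\int\eta\,d\lambda\leq\rho+(1-\rho)\int\eta\,d\mu$. Using $\eta\geq0$ and $\eta\geq1-td^2/2$, we get
\[
\kappa(1-t\varepsilon)\leq\kappa\int\eta\,d\lambda_1\leq\int\eta\,d\lambda\leq\rho+(1-\rho)\sqrt{\pi/t}.
\]
Let $\ell=(\kappa-\rho)/(1-\rho)$ and $t=9\pi/(4\ell^2)$. Then $\kappa t\varepsilon\geq(\kappa-\rho)/3$, that is,
\[
\varepsilon\geq\frac4{27\pi}\cdot\frac{(\kappa-\rho)\ell^2}\kappa.
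\]
Since $27\pi/4<22$, the inequality follows.

For the example, let $G=\mathbb R/\mathbb Z$, $\lambda=\rho\delta_0+(1-\rho)\mu$ and $\kappa\lambda_1=\rho\delta_0+(1-\rho)\mu|_{[-\ell/2,\ell/2]}$. Then $\rho^+(\lambda)=\rho$. Testing on $\cos2\pi x$ gives
\[
1-\rho^+(\lambda_1)\leq\frac{1-\rho}\kappa\int_{-\ell/2}^{\ell/2}(1-\cos2\pi x)\,dx\leq\frac{\pi^2}6\cdot\frac{(\kappa-\rho)^3}{\kappa(1-\rho)^2}.\qquad\square
\]

\bigskip

We turn to finite covers. Let $\Delta$ be the nonnegative Laplacian. We need three standard facts.

\begin{enumerate}
\item[(H1)] If $\Lambda$ is discrete with $\delta\geq D/2$, the bottom of the spectrum of $\Delta$ on $\Lambda\backslash\HH$ is $\delta(D-\delta)$ (Elstrodt, Patterson and Sullivan; see \cite{sullivan}).
\item[(H2)] If $\Lambda$ is geometrically finite, then $\Delta$ has finitely many eigenvalues in $[0,D^2/4)$ on $\Lambda\backslash\HH$ (Lax and Phillips \cite{lp}).
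\item[(H3)] Let $T_Rf(y)=\int_{B(y,R)}f$. There is a function $h_R$ such that $\Delta f=s(D-s)f$ implies $T_Rf=h_R(s)f$. On $L^2$ of any discrete quotient, $T_R$ is the corresponding function of $\Delta$ (Selberg \cite{selberg}). The function $h_R$ is positive and increasing on $[D/2,D]$, and $|h_R(s)|\leq h_R(D/2)$ when $\mathrm{Re}\,s=D/2$. For $s\in[D/2,D]$ we have $R^{-1}\log h_R(s)\to s$ as $R\to\infty$.
\end{enumerate}

Let $X=\Gamma'\backslash\Gamma$ with the uniform measure, and let $V$ be one of $L^2(X)$, $L^2_0(X)$ or the trivial representation $\mathbb R$. For $L\leq\Gamma$, let $\mathcal H_L(V)$ be the Hilbert space of functions $f:\HH\to V$ with $f(\gamma y)=\gamma f(y)$ for all $\gamma\in L$, with
\[
\|f\|^2=\frac1{|Z_L|}\int_{L\backslash\HH}\|f(y)\|_V^2\,dy.
\]
Here $Z_L$ is the finite subgroup of $L$ acting trivially on $\HH$.

A function $\tilde f$ on $(L\cap\Gamma')\backslash\HH$ defines an element $f$ of $\mathcal H_L(L^2(X))$ by $f(y)(\Gamma'\gamma)=\tilde f(\gamma y)$ for $\gamma\in L$, with the value $0$ on the other cosets. This map commutes with $\Delta$ and is a multiple of an isometry. For $L=\Gamma$ it is onto, and it identifies $\mathcal H_\Gamma(L_0^2(X))$ with a subspace of $L_0^2(\Gamma'\backslash\HH)$. In general $\mathcal H_L(L^2(X))$ is a direct sum of such spaces, one for each $L$-orbit on $X$, so (H3) applies to it.

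The next lemma is a form of the collar lemma of Gamburd \cite{gamburd} and Magee \cite{magee}. We include a short proof that covers all $\Gamma'$.

\begin{lemma}\label{collar}
Let $\Lambda$ be geometrically finite and $D/2<\sigma\leq D$. There is a compact set $K\subset\HH$ and $c>0$, independent of $\Gamma'$, such that every unit eigenfunction $f\in\mathcal H_\Lambda(L^2(X))$ with eigenvalue at most $\sigma(D-\sigma)$ satisfies $\int_K\|f(y)\|^2dy\geq c^2$.
\end{lemma}

\noindent\textbf{Proof. }Fix $b$ with $\sigma(D-\sigma)<b<D^2/4$. Let $\Pi$ be the spectral projection of $\Delta$ on $\mathcal H_\Lambda(\mathbb R)$ for $[0,b]$. It has finite rank by (H2). The scalar function $u(y)=\|f(y)\|$ is a unit vector in $\mathcal H_\Lambda(\mathbb R)$, and $|\nabla u|\leq\|\nabla f\|$ almost everywhere. Hence
\[
b\|u-\Pi u\|^2\leq\|\nabla u\|^2\leq\sigma(D-\sigma).
\]
So $\|\Pi u\|\geq2c$, where $4c^2=1-\sigma(D-\sigma)/b$. Since $\Pi$ has finite rank, there is a compact $K$ for which the operator $\Pi(1-1_{\Lambda K})$ has norm at most $c$. Then $\|1_{\Lambda K}u\|\geq c$, and the lemma follows. $\square$\bigskip

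We now apply (Mass) to a positive definite kernel of the kind used in \cite{sx,gamburd}. Its radius will be a constant independent of $\Gamma'$.
\bigskip

\noindent\textbf{Proof of Theorem \ref{hyp}. }All constants below are independent of $\Gamma'$. For a bounded, compactly supported function $u\geq0$ on $\HH$, define $E_u:V\to\mathcal H_L(V)$ and a symmetric, finitely supported measure $w_u$ on $\Gamma$ by
\[
(E_uv)(y)=\sum_{\gamma\in L}u(\gamma^{-1}y)\,\gamma v,\qquad w_u(\gamma)=\int_\HH u(y)u(\gamma^{-1}y)\,dy.
\]
Unfolding gives $E_u^*f=\int_\HH uf$, so $E_u^*E_u=M_{w_u1_L}$ on $V$. Also $T_RE_u=E_{T_Ru}$.

Let $K$ be as in Lemma \ref{collar}. For $z\in K$ let $u=1_{B(z,1)}$, $E=E_u$ and $w=w_{T_Ru}$. We obtain
\begin{equation}
M_{w1_L}=E^*T_R^2E\quad\text{on }V.\tag{Ker}
\end{equation}
Since $\Gamma$ acts properly and $K$ is compact, $\|E\|^2\leq|w_u|\leq C_0$, with $C_0$ independent of $z$, $R$, $L$ and $V$.

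We apply (Ker) and (H3) three times. The choices $(L,V)=(\Gamma,\mathbb R)$ and $(\Lambda,\mathbb R)$, together with (H1), give
\[
|w|\leq C_0h_R(D)^2\qquad\text{and}\qquad|w1_\Lambda|\leq C_0h_R(\delta)^2.
\]
The choice $(\Gamma,L_0^2(X))$ and the hypothesis on $\Gamma'$ give
\[
M_w\leq C_0h_R(s_0)^2\quad\text{on }L_0^2(X).
\]

Now take $(L,V)=(\Lambda,L^2(X))$. Suppose that $(\Lambda\cap\Gamma')\backslash\HH$ has $n\geq1$ orthonormal eigenfunctions with eigenvalues $s_j(D-s_j)$, where $s_j\in[\sigma,D]$. They give orthonormal eigenfunctions $f_1,\ldots,f_n\in\mathcal H_\Lambda(V)$. By (H3),
\[
E^*f_j=h_1(s_j)f_j(z)\qquad\text{and}\qquad h_1(s_j)\geq h_1(D/2)>0.
\]
Averaging over $K$ and using Lemma \ref{collar}, we can choose $z\in K$ so that $\sum_j\|E^*f_j\|^2\geq2c_1n$, where $c_1>0$ is a constant.

Let $P$ be the orthogonal projection onto the span of the $f_j$. The positive operator $E^*PE$ has rank at most $n$, norm at most $C_0$ and trace at least $2c_1n$. If $k$ of its eigenvalues are at least $c_1$, then $2c_1n\leq kC_0+c_1n$. Hence
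\[
k\geq c_1n/C_0.
\]
Since $T_R^2\geq h_R(\sigma)^2P$, it follows from (Ker) that $M_{w1_\Lambda}$ has at least $k$ eigenvalues that are at least $c_1h_R(\sigma)^2$. Applying (Mass) to $w1_\Lambda\leq w$, we get
\[
c_1^2h_R(\sigma)^4\leq C_0^2h_R(\delta)^2\Big(h_R(s_0)^2+\frac{h_R(D)^2}k\Big).
\]
This holds for every $R>0$. As $4\sigma>2\delta+2s_0$, by (H3) we can fix $R$, independently of $\Gamma'$, such that $C_0^2h_R(\delta)^2h_R(s_0)^2\leq c_1^2h_R(\sigma)^4/2$. Then
\[
n\leq\frac{C_0}{c_1}k\leq\frac{2C_0^3\,h_R(\delta)^2h_R(D)^2}{c_1^3\,h_R(\sigma)^4}.
\]
By (H2), the spectrum of $(\Lambda\cap\Gamma')\backslash\HH$ in $[0,\sigma(D-\sigma)]$ is discrete, so this proves the theorem. $\square$\bigskip

\noindent\textbf{Proof of Corollary \ref{thin}. }For congruence subgroups $\Gamma'$ of $\SL_2(\mathbb Z)$, the spectrum on $L_0^2(\Gamma'\backslash\HH^2)$ is at least $1/4-(7/64)^2$ by Kim and Sarnak \cite[Appendix 2]{kim}. For congruence subgroups of $\SL_2(\mathbb Z[i])$, the bound $7/64$ of Blomer and Brumley \cite{bb} at the complex place shows that the spectrum on $L_0^2(\Gamma'\backslash\HH^3)$ is at least $1-(7/32)^2$. So Theorem \ref{hyp} applies to all $\Gamma'=\Gamma(N)$, with $s_0=39/64$ and $s_0=39/32$ respectively. In case (a) we use that finitely generated Fuchsian groups are geometrically finite.

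Let $W_N$ be the span of the $L^2$ eigenfunctions on $\Lambda(N)\backslash\HH$ with eigenvalue at most $\sigma(D-\sigma)$, viewed as functions on $\HH$. The dimensions of the $W_N$ are bounded, and $W_N\subseteq W_{N'}$ whenever $N$ divides $N'$. Choose $N_0$ with $\dim W_{N_0}$ maximal. Then $W_N\subseteq W_{NN_0}=W_{N_0}$ for all $N$. This proves (b), and shows in case (a) that the functions in $W_N$ are invariant under both $\Lambda(N)$ and $\Lambda(N_0)$.

In case (a) the group $\Lambda$ is non-elementary, hence Zariski dense. By strong approximation \cite{mvw,weis}, its closure in $\SL_2(\widehat{\mathbb Z})$ is open. Replacing $N_0$ by a multiple, we may assume that the closure contains the kernel of reduction modulo $N_0$. Let $\gamma\in\Lambda(\gcd(N,N_0))$. By the Chinese remainder theorem, some element of $\SL_2(\widehat{\mathbb Z})$ is congruent to the identity modulo $N_0$ and to $\gamma$ modulo $N$. This element lies in the closure of $\Lambda$, so there is $\gamma'\in\Lambda(N_0)$ with $\gamma'\equiv\gamma\pmod N$. Thus $\gamma\in\Lambda(N)\Lambda(N_0)$, and $\gamma$ fixes every function in $W_N$. $\square$

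\end{document}
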